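\documentclass[12pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Nm}{\mathrm{N}}
\newcommand{\Nrd}{\operatorname{Nrd}}
\newcommand{\Rea}{\operatorname{Re}}
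\newcommand{\Ht}{\mathsf{h}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sump}{\sideset{}{'}\sum}

\begin{document}

\title{Higher Chow cycles on products of Shimura curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that Beilinson's regulator on higher Chow cycles of type $(2,1)$ is surjective for the self-product of a Shimura curve over a totally real field $F$, at all real places at once. In particular, these surfaces satisfy the Hodge-$\mathcal{D}$-conjecture. For suitable pairs of modular elliptic curves over $F$ we obtain $[F:\Q]$ independent classes, which is the order of vanishing of the $L$-function. The cycles are supported on Hecke correspondences, and their existence is proved by means of a double Dirichlet series.
\end{abstract}

\maketitle

\section{Introduction}

For a smooth projective surface $S$, Bloch's higher Chow group $\CH^2(S,1)$ \cite{Bl} carries a regulator map to real Deligne cohomology. When $S$ is defined over a number field, Beilinson's conjectures \cite{Be} predict that the image spans the target. Over $\C$ this surjectivity is called the Hodge-$\mathcal{D}$-conjecture. It fails for very general surfaces of degree $\geq5$ in $\mathbb{P}^3$ \cite{MSt}, but is expected for surfaces defined over $\bar{\Q}$.

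Most known cycles have been found by deformation. Chen and Lewis \cite{CL} proved the Hodge-$\mathcal{D}$-conjecture for general $K3$ and abelian surfaces, and lattice-polarized families were treated in \cite{CDKL}. Ma and Sato \cite{MS} gave explicit indecomposable cycles on very general members of families of Picard rank $3$ to $17$, by degenerating to Kummer surfaces of products of elliptic curves. Such methods do not reach a prescribed surface over a number field, which is where the conjecture belongs.

The basic theorem in that setting is Beilinson's, for products of two modular curves \cite{Be}. It rests on modular units. Over a totally real field $F\neq\Q$ the modular curves are replaced by Shimura curves, which have no cusps, and the expected rank grows with $[F:\Q]$. For the difficulty of finding classes already in rank two, see \cite{ABH}. The natural substitutes for modular units are functions on Hecke correspondences with zeros and poles at CM points. Garc\'ia \cite{Ga1}, \cite{Ga2} related the corresponding currents to $L$-values, and Ma \cite{Ma} built higher Chow cycles on orthogonal modular varieties from Borcherds products. What has been missing, to our knowledge, is a proof that the divisors of these functions can be cancelled without cancelling the regulator. The purpose of this paper is to supply it.

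Let $F$ be a totally real field of degree $d$, and $B$ a quaternion division algebra over $F$ split at exactly one real place. Let $C$ be the canonical model over $F$ of the Shimura curve for $B^\times/F^\times$, of any level. Our main result is the following.

\begin{theorem}\label{main}
The regulator
\[
\CH^2(C\times_FC,1)\otimes\R\longrightarrow H^3_{\mathcal{D}}((C\times_FC)_{/\R},\R(2))
\]
is surjective. Cycles supported on Hecke correspondences and on fibers of the two projections suffice. Moreover, for every embedding $F\to\C$, the complex surface $C_{\C}\times C_{\C}$ satisfies the Hodge-$\mathcal{D}$-conjecture.
\end{theorem}

The target here is the sum over all real places of $F$. The classes are also integral away from the level, in the following sense. Let $\Sigma$ be a finite set of primes outside which $B$ is split and the level is maximal.

\begin{theorem}\label{integral}
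Let $A_1,A_2$ be quotients of the Jacobian of $C$ over $F$ with $\mathrm{Hom}_{\bar F}(A_1,A_2)=0$. Then the real Deligne cohomology of $h^1(A_1)\otimes h^1(A_2)$ is spanned by regulators of classes in $H^3_{\mathcal{M}}(h^1(A_1)\otimes h^1(A_2),\Q(2))$ which are integral outside $\Sigma$.
\end{theorem}

\begin{corollary}\label{rank}
Let $E_1,E_2$ be modular elliptic curves over $F\ne\Q$ which are not isogenous over $\bar F$. Assume that $d$ is odd, or that they have a common prime of multiplicative reduction. Then $H^3_{\mathcal{M}}(h^1(E_1)\otimes h^1(E_2),\Q(2))$ contains
\[
d=\operatorname{ord}_{s=1}L(h^1(E_1)\otimes h^1(E_2),s)
\]
classes, integral at all primes of good reduction, whose regulators are linearly independent over $\R$.
\end{corollary}

We do not prove integrality at the bad primes, an upper bound for the rank, or the formula for the leading coefficient. Unlike those of \cite{MS}, our cycles are not explicit.

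The proof is by duality. Suppose that a $(1,1)$-form $\omega$ is orthogonal to all regulators. Then there is a function $\ell$ on CM points whose restriction to each special curve is a potential of $\omega$ plus a linear form on the Picard group. We rule this out in three steps.
\begin{enumerate}
\item Modularity of CM divisors and a descent show that $\ell$ has polynomial growth.
\item We form a double Dirichlet series from $\ell$ and the CM periods of $\omega$. Summing along each curve continues it in one direction. Summing over the curves through each point gives a functional equation.
\item The resulting continuation shows that the periods are small on average. Equidistribution on $\mathrm{Sp}_4$ shows that they are not, unless they all vanish.
\end{enumerate}
This works on compact orthogonal Shimura surfaces in general (Theorem \ref{period}). For $C\times C$ we then find a nonzero period. Step (1) adapts the quantitative Sturm bound and descent of Pollack \cite{Po}; see also \cite{BR}. The use of Bochner's tube theorem in step (2) is borrowed from the theory of multiple Dirichlet series \cite{BFH}, and the residue of our series is of Kohnen--Skoruppa type \cite{KS}.

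In \S\ref{s2} we recall special cycles. In \S\ref{s3} we recall the regulator and state Theorem \ref{period}. Step (1) and the analysis on a single curve are in \S\ref{s4}, and steps (2) and (3) are in \S\ref{s5}. In \S\ref{s6} we specialize to $C\times C$.

Throughout, $A$ denotes a positive exponent which may change from line to line. It never depends on $\eps$, on the parameter $\nu$ below, or on the number of derivatives taken. Implied constants may depend on these, but not on the lattices $\fa,\Lambda$.

\section{Orthogonal Shimura surfaces}\label{s2}

We write $\OO$, $D$, $\A$ for the integers, discriminant and adeles of $F$, and $\Nm$ for the norm to $\Q$.

\subsection{The surfaces}

Let $(V_f,Q)$ be a quadratic space of rank $4$ over $\A_f$. Assume that for every real place $\sigma$ it comes from an anisotropic $F$-space $V^\sigma$ of signature $(2,2)$ at $\sigma$ and $(4,0)$ at the other real places. Put $H^\sigma=\SO(V^\sigma)$, and let $\D^\sigma$ be the space of oriented negative planes in $V^\sigma\otimes_\sigma\R$.

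Fix an $\hat\OO$-lattice $L\subset V_f$ with $Q(L)\subset\hat\OO$, and let $L^\vee$ be its dual for the trace form. Let $K\subset\SO(V_f)$ be a neat compact open subgroup preserving $L$ and acting trivially on $L^\vee/L$. By the theory of conjugates of Shimura varieties \cite[Ch.~II]{Mi}, there is a smooth projective surface $X$ over $F$ whose points over all embeddings $F\to\C$ are
\[
X(\C)=\coprod_\sigma H^\sigma(F)\backslash(\D^\sigma\times\SO(V_f)/K).
\]
Complex conjugation $F_\infty$ reverses the orientation of the plane. We write the connected components as $X_i=\Gamma_i\backslash\D$, with $\D$ a product of two discs. Each has a place $\sigma_i$, a space $V_i=V^{\sigma_i}$, and a lattice $L_i\subset V_i$ with $L_i^\vee/L_i=L^\vee/L$. Let $H_\infty$ be the identity component of $\SO(V_i\otimes_\Q\R)$, and fix a Euclidean norm $|\cdot|$ on $V_i\otimes_\Q\R$.

A vector $x\in V_i$ with $Q(x)$ totally positive defines a totally geodesic disc $\D_x=\{z\perp x\}$. A pair $x$ spanning a totally positive plane defines a point $z(x)\in\D$.

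\subsection{Special cycles}

\begin{definition}
A \emph{marked lattice} is a projective $\OO$-module $\Lambda$ of rank $1$ or $2$, with a totally positive definite form $q$ and a linear map $\Lambda\to L^\vee/L$. A \emph{realization} on $X_i$ is an isometric embedding $x:\Lambda\to L_i^\vee$ inducing this map.
\end{definition}

Only marked lattices having a realization will contribute to our sums. We write $\fa$ for those of rank one and $\Lambda$ for those of rank two. The notation $\fa\subset\Lambda$ means that $\fa$ is saturated and has the induced structure, and we then call $\Lambda$ an \emph{extension} of $\fa$. Put
\[
Z(\fa)=\coprod_i\coprod_{x\bmod\Gamma_i}\Gamma_{i,x}\backslash\D_x,\qquad
Z(\Lambda)=\sum_i\sum_{x\bmod\Gamma_i}z(x),
\]
where $x$ runs over the realizations. If $\fa\subset\Lambda$, the second sum also defines a divisor $Z(\fa,\Lambda)$ on $Z(\fa)$, with image $Z(\Lambda)$. These are Kudla's weighted cycles \cite[\S5]{Ku}. Conjugation is functorial in the Shimura datum, so they are all defined over $F$.

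Let $\|\Lambda\|$ be the squared covolume for $\Tr q$, normalized to be $1$ for $\OO$ and $\OO^2$ with the standard forms. A fractional ideal $\fb$ with form $nt^2$ has norm $\Nm(n)\Nm(\fb)^2$. Giving $\Lambda/\fa$ the form of $\fa^\perp$, we have $\|\Lambda\|=\|\fa\|\,\|\Lambda/\fa\|$. We use the following consequences of Minkowski's theorem and the compactness of $\Gamma_i\backslash H_\infty$.
\begin{itemize}
\item The norms $\|\fa\|,\|\Lambda\|$ are bounded below. There are $O(Y)$ classes $\fa$, and $O(Y^A)$ classes $\Lambda$, of norm $\le Y$.
\item Every $\Lambda$ contains some $\fa$ with $\|\fa\|\ll\|\Lambda\|^{1/2}$.
\item $\deg Z(\Lambda)\ll\|\Lambda\|^A$, and $Z(\fa)$ has area $\ll\|\fa\|^A$.
\end{itemize}
The symbol $\sum'$ denotes a sum over isomorphism classes, weighted by the inverse order of the automorphism group. For extensions of a fixed $\fa$, isomorphisms are the identity on $\fa$.

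\subsection{A counting lemma}

Put $M=\|\fa\|$. We identify $\fa$ with one of finitely many fractional ideals, with form $mt^2$, where all conjugates of $m$ are $\asymp M^{1/d}$. A realization is then a vector $x$ with $Q(x)=m$. Fix an integer $e\geq1$ killing $L^\vee/L$ and put $\fn=e\fa$.

\begin{lemma}\label{count}
Fix $i$ and a fractional ideal $\fb$. Consider the pairs $(x,x')$ where $x$ realizes $\fa$, $|x|\ll M^{1/2d}$, and $x'\in\fb^{-1}L_i^\vee/\fb^{-1}\fn x$. The bivectors $\xi=x\wedge x'$ lie in a fixed lattice, and each $\xi\ne0$ arises from $O(M^\eps|\xi|^A)$ pairs.
\end{lemma}

\begin{proof}
The plane of $\xi$ is anisotropic. So $Q$ on it is a multiple of the norm form of a quadratic extension of $F$, with all data of height $O(|\xi|^A)$. The divisor bound and Dirichlet's unit theorem leave $O(M^\eps|\xi|^A)$ choices for $x$. Then $x'$ is determined up to a vector $sx\in\fb^{-1}L_i^\vee$. As $s\xi$ lies in a fixed lattice, there are $O(|\xi|^d)$ classes of such $s$.
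\end{proof}

\section{Higher Chow cycles and CM periods}\label{s3}

\subsection{The regulator}

Let $S$ be a smooth projective surface over $F$. An element of $\CH^2(S,1)$ is represented by a sum $\sum_j(Z_j,f_j)$, where $f_j$ is a nonzero rational function on a curve $Z_j$ and $\sum_j\operatorname{div}f_j=0$. The complexified dual of $H^3_{\mathcal{D}}(S_{/\R},\R(2))$ is the space of classes $\omega\in H^{1,1}(S(\C))$ with $F_\infty^*\omega=-\omega$. Up to a constant, the regulator is
\[
\omega\longmapsto\sum_j\int_{Z_j(\C)}\log|f_j|\,\omega .
\]

A harmonic form on $X(\C)$ is \emph{mixed} if it is locally $a\,dz_1\wedge d\bar z_2+b\,d\bar z_1\wedge dz_2$. Given such a form $\omega$, let $p$ be the function on $Z(\fa)$ obtained by dividing $\omega|_{Z(\fa)}$ by the hyperbolic area form. For any function $v$ on $Z(\fa)$ we put
\[
c[v](\Lambda)=\sum_{z\in Z(\fa,\Lambda)}v(z),
\]
and we let $v^\tau$ be $v$ on the components over the place $\tau$ and zero elsewhere. The numbers $c[p^\tau](\Lambda)$ are the \emph{CM periods} of $\omega$.

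\begin{theorem}\label{period}
Let $\omega$ be a mixed form with $F_\infty^*\omega=-\omega$. Assume that it is orthogonal to all elements of $\CH^2(X,1)$ supported on the images of the curves $Z(\fa)$. Then $c[p^\tau](\Lambda)=0$ for every real place $\tau$ and every marking of $\Lambda=\OO^2$, with $\fa=\OO\oplus0$.
\end{theorem}

We fix such an $\omega$ until the end of \S\ref{s5}.

\subsection{The function $\ell$}

Let $\Delta\ge0$ be the hyperbolic Laplacian on $Z(\fa)$.

\begin{lemma}\label{ell}
The function $p$ has mean zero on each component of $Z(\fa)$. Let $u=-2\pi\Delta^{-1}p$, also of mean zero. There are numbers $\ell(\Lambda)$, independent of $\fa$, such that for every $\fa$ the function
\begin{equation}\label{decomp}
\lambda(\Lambda)=\ell(\Lambda)-c[u](\Lambda)\qquad(\Lambda\supset\fa)
\end{equation}
is the value at $Z(\fa,\Lambda)$ of a homomorphism $\mathrm{Pic}(Z(\fa))\to\C$.
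\end{lemma}

\begin{proof}
Let $Z$ be an $F$-component of $Z(\fa)$ with constant field $k$. The cycles $(Z,a)$ with $a\in k^\times$ give
\[
\sum_{\iota:k\to\C}\log|\iota a|\int_{Z_\iota}\omega=0.
\]
Complex conjugate components have equal integrals. So all the integrals vanish, by weak approximation.

By hypothesis, the rule $\sum\operatorname{div}f_j\mapsto\sum\int\log|f_j|\,\omega$ is well defined on a subgroup of the zero-cycles of $X$. Extend it to a homomorphism $\ell$ from all zero-cycles to $\C$, and put $\ell(\Lambda)=\ell(Z(\Lambda))$. On $Z(\fa)$ we have $\frac{i}{\pi}\partial\bar\partial u=\omega$. The Poincar\'e--Lelong formula gives $\ell(\operatorname{div}f)=u(\operatorname{div}f)$, so $\ell-u$ kills principal divisors.
\end{proof}

\begin{lemma}\label{ubound}
For every $j$ we have $\|p\|_{C^j}\ll1$ and $\|u\|_{C^j}\ll M^\eps$.
\end{lemma}

\begin{proof}
The curves are totally geodesic in the compact manifold $X(\C)$. This gives the first bound, and a lower bound for their injectivity radii. They are congruence Shimura curves, so their first eigenvalue is at least $3/16$, by the Jacquet--Langlands correspondence and \cite{GJ}. Hence
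\[
\|e^{-t\Delta}p\|_\infty\ll\min(1,M^Ae^{-3t/16}).
\]
Integration over $t$ gives $\|u\|_\infty\ll\log(2+M)$. Elliptic regularity bounds the derivatives.
\end{proof}

\section{Generating series on a special curve}\label{s4}

\subsection{Automorphic forms attached to $\fa$}\label{s41}

Let $r$ denote the Weil representation of the metaplectic cover of $\SL_2(\A)$. Write $\mathbf{m}(a)=\mathrm{diag}(a,a^{-1})$, and let $N$ be the upper unipotent subgroup. Let $\fn^\vee$ be the dual of $\fn$ for the trace form of $mt^2$, and put $\mathcal{S}=L^\vee/L\times\fn^\vee/\fn$. Thus $|\mathcal{S}|\ll M$. For a realization $x$ of $\fa$ and $(\mu,s)\in\mathcal{S}$, let $\phi_{x,\mu,s}$ be the characteristic function of
\[
\{y\in x^\perp\otimes\A_f\mid y+sx\in\mu+\hat L_i\}.
\]
This is the contraction of the characteristic functions of $\mu+\hat L_i$ and $s+\hat\fn$ along the line of $x$. Contraction is equivariant for the Weil representations. Hence these functions transform under the cover of $\SL_2(\hat\OO)$ by a unitary representation on $\C^{\mathcal{S}}$ which does not depend on $i$ or $x$.

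Let $a$ be a finite idele generating $\fb$, and let $n\in F$ be totally positive. To $(\mu,s)$ we attach the extension
\[
F^2\cap\bigl((\hat\fa\oplus0)+\hat\OO\cdot(s,a)\bigr),\qquad q=mt_1^2+nt_2^2,
\]
in which $(s,a)$ is marked by $\mu$. Its realizations extending $x$ are the vectors $y\in x^\perp$ with $Q(y)=n$ and $\phi_{x,\mu,s}(ay)=1$. Every extension of $\fa$, with an isometry from $\Lambda/\fa$ to $(\fb,nt^2)$, arises exactly $e^d$ times. So a function $c$ on extensions gives vectors $c_a(n)\in\C^{\mathcal{S}}$, with entry zero where there is no realization.

We consider $\C^{\mathcal{S}}$-valued automorphic functions which transform by the above representation. We say that such a function has \emph{coefficients} $(c,h)$ if, for $a_\infty$ totally positive, its Fourier coefficient of index $n\neq0$ at $\mathbf{m}(a)$ is
\begin{equation}\label{coef}
\chi(a_f)\,|a|^{3/2}\,h(a_\infty^2n)\,c_{a_f}(n).
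\end{equation}
Here $\chi(a_f)$ is the factor of modulus one in the Weil representation. There are two examples.

The first comes from the theorem of Borcherds \cite{Bo} and Yuan--Zhang--Zhang \cite{YZZ}. It says that any linear form on the Picard group of a Shimura curve, applied to the generating series of weighted special divisors, gives a holomorphic Hilbert modular form of weight $3/2$, compatibly with the Weil representation. By Lemma \ref{ell} we obtain a holomorphic form $\Phi=\Phi_\fa$ with coefficients $(\lambda,e^{-2\pi\Tr})$. It may have a constant term.

For the second, let $v$ be a smooth function on $Z(\fa)$ with mean zero on each component. Let $h$ be smooth with compact support in the totally positive cone of $F\otimes\R$, and let $k$ be a smooth radial kernel of compact support on the disc. Choose base points $z_x\in\D_x$, and put
\[
\phi_\infty(y)=h(Q(y))\,k(\mathrm{dist}(z(x,y),z_x)).
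\]
With $H_{x,\infty}$ the stabilizer of $x$, define
\[
\Theta(v)(g)_{\mu,s}=\sum_{i,\;x\bmod\Gamma_i}\int_{\Gamma_{i,x}\backslash H_{x,\infty}}v(\gamma z_x)\sum_{y\in x^\perp}r(g)(\phi_{x,\mu,s}\otimes\phi_\infty)(\gamma^{-1}y)\,d\gamma .
\]
Unfolding shows that $\Theta(v)$ has coefficients $(c[k*v],h)$. Its constant term is zero, because $x^\perp$ is anisotropic and $v$ has mean zero.

Let $\Omega_\tau$ be the Casimir operator at $\tau$, shifted so that it kills $\Phi$. In the Weil representation it acts as a real multiple of the Casimir operator of the orthogonal group at $\tau$. That group is compact on the components not over $\tau$. Therefore
\begin{equation}\label{casimir}
\Omega_\tau\Theta(v)=c_0\,\Theta(\Delta v^\tau),\qquad c_0\in\R^\times.
\end{equation}

\subsection{Polynomial growth}

Fix a finite set $\mathcal{A}$ of finite ideles representing the ideal classes. Fix a Siegel set $\mathfrak{S}$ which covers the quotient of $\SL_2(\A)$. Its elements are $g=n\,\mathbf{m}(a)k$ with $a_f\in\mathcal{A}$, $k$ in the maximal compact subgroup, and all components of $a_\infty$ comparable and bounded below. The height of $g$ is $\Ht=|a|^2$.

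\begin{proposition}\label{growth}
We have $|\ell(\Lambda)|\ll\|\Lambda\|^A$, and $\|\Phi_\fa\|\ll M^A\Ht^{3/4}$ on $\mathfrak{S}$.
\end{proposition}

\begin{proof}
For $a\in\mathcal{A}$ let $f_a(z)=\sum_n\lambda_a(n)e^{2\pi i\Tr(nz)}$ be the classical expansion of $\Phi_\fa$, including $n=0$. Let $\mathcal{M}(\fa)$ be the supremum of $\|f_a(z)\|$ over $a\in\mathcal{A}$ and over the region where all $\operatorname{Im}z_\sigma\ge\delta$. Here $\delta>0$ is small and fixed. Then $\|\Phi_\fa\|\ll\mathcal{M}(\fa)\Ht^{3/4}$ on $\mathfrak{S}$. By automorphy and unitarity, Hecke's argument gives
\begin{equation}\label{hecke}
\|\lambda_a(n)\|\ll\mathcal{M}(\fa)(1+\Tr n)^{3d/2}.
\end{equation}

The indices $n$ lie in an ideal of norm $\gg1/M$. So in the above region the terms with $\Tr n>M^{1/2d}$ sum to $o(\mathcal{M}(\fa))$ as $M\to\infty$.

We also need to bound the constant term. Choose $\gamma\in\SL_2(F)\cap\mathbf{m}(a)\SL_2(\hat\OO)\mathbf{m}(a)^{-1}$ and a point $z$ at which the automorphy factor of $\gamma$ has modulus $\ge2$. For $\delta$ small, both $z$ and $\gamma z$ lie in the region. Then $\|f_a(\gamma z)\|\ge2\|f_a(z)\|$, so
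\[
\|\lambda_a(0)\|\le3\sup\|f_a-\lambda_a(0)\|.
\]
Consequently, for $M$ large,
\[
\mathcal{M}(\fa)\ll M^A\max\{|\lambda(\Lambda)|\;:\;\Lambda\supset\fa,\ \|\Lambda\|\ll M^{3/2}\}.
\]

Each such $\Lambda$ contains some $\fa'$ with $\|\fa'\|\ll M^{3/4}$. Apply \eqref{decomp} to both $\fa$ and $\fa'$, and use Lemma \ref{ubound} and \eqref{hecke}. This gives
\[
\mathcal{M}(\fa)\ll M^A\Bigl(1+\max_{\|\fa'\|\ll M^{3/4}}\mathcal{M}(\fa')\Bigr).
\]
Only finitely many $\fa$ have bounded norm. By induction $\mathcal{M}(\fa)\ll M^{5A}$. To bound $\ell(\Lambda)$, use \eqref{decomp} and \eqref{hecke} for some $\fa\subset\Lambda$ with $\|\fa\|\ll\|\Lambda\|^{1/2}$.
\end{proof}

Near the cusps we need a sharper estimate. Let $\Phi^\flat$ be $\Phi$ minus its constant term.

\begin{lemma}\label{cusp}
Let $\Psi$ be a right derivative, of any fixed order, of $\Phi^\flat$ or of $\Theta(v)$ with $\|v\|_\infty\le1$. For every $\nu$ we have on $\mathfrak{S}$
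\[
\|\Psi\|\ll M^\eps\Ht^{3/4}\cdot
\begin{cases}(M/\Ht)^A&(\Ht\le M),\\ (M/\Ht)^\nu&(\Ht\ge M).\end{cases}
\]
For $k$ of fixed support, the implied constant depends only on some $C^j$-norm of $k$.
\end{lemma}

\begin{proof}
We bound the sum of the absolute values of the components. Given $x$, the triples $(y,\mu,s)$ with $\phi_{x,\mu,s}(a_fy)=1$ correspond bijectively to the classes $x'\in\fb^{-1}L_i^\vee/\fb^{-1}\fn x$, where $y$ is the projection of $x'$ to $x^\perp$.

For $\Theta(v)$ the terms $y=0$ contribute nothing. Thicken the integral over $H_{x,\infty}$ by a fixed transversal ball and unfold. The sum over $x\bmod\Gamma_i$ becomes an integral over the compact space $\Gamma_i\backslash H_\infty$ of a sum over realizations with $|x|\ll M^{1/2d}$. We have $|\xi|\ll M^{1/2d}|y|$ for $\xi=x\wedge x'$. So Lemma \ref{count} and the rapid decay of Schwartz functions give, for any $\nu'$,
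\begin{equation}\label{xisum}
\|\Psi\|\ll M^\eps\Ht^{3/4}\sum_{\xi\ne0}|\xi|^A\bigl(1+|\xi|(\Ht/M)^{1/2d}\bigr)^{-\nu'}.
\end{equation}

For $\Phi^\flat$, choose for each nonzero coefficient a realization with $z(x,x')$ in a fixed compact set. Then $|x|\ll M^{1/2d}$ and $|\xi|^2\asymp M^{1/d}\Tr n$. By Proposition \ref{growth} and Lemma \ref{ubound} the coefficient is $O(M^\eps|\xi|^A)$. Thus \eqref{xisum} holds again.

The sum in \eqref{xisum} runs over a fixed lattice, which gives the lemma.
\end{proof}

\subsection{The Rankin--Selberg series}

Let $v,v'$ be smooth with mean zero on each component, and with every $C^j$-norm $O(M^\eps)$. Let $c$ be $\lambda$ or $c[v]$, and let $c'=c[v']$. For $\kappa\in C_c^\infty(\R_{>0})$ put
\[
S(Y)=\sum_{0\neq\fc\subset\OO}\Nm\fc\sump_{\Lambda\supset\fa}c(\Lambda)\overline{c'(\Lambda)}\;\kappa\bigl(\Nm\fc^2\|\Lambda/\fa\|/Y\bigr).
\]
Put also $R(s)=\sum'_{\Lambda\supset\fa}c(\Lambda)\overline{c'(\Lambda)}\|\Lambda/\fa\|^{-s}$ and $\tilde\kappa(s)=\int\kappa(t)t^{s-1}dt$. For $\Rea s$ large,
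\begin{equation}\label{mellin}
\int_0^\infty S(Y)Y^{-s-1}dY=\tilde\kappa(s)\,\zeta_F(2s-1)R(s).
\end{equation}

\begin{proposition}\label{rs}
There is $\beta(c,c')\ll M^A$ such that, for $Y\ge1$ and $\nu\ge A$,
\begin{equation}\label{asymp}
S(Y)=Y^{3/2}\Bigl(\tilde\kappa(3/2)\,\beta(c,c')+O\bigl(M^{1/2+\eps}(M/Y)^\nu\bigr)\Bigr).
\end{equation}
We have $\beta(\lambda,c')=0$. The form $\beta(v,v')=\beta(c[v],c[v'])$ is Hermitian, positive semidefinite and continuous for the $C^\infty$-topology. It satisfies
\[
\beta(\Delta v^\tau,v')=\beta(v,\Delta v'^\tau).
\]
\end{proposition}

\begin{proof}
\emph{Step 1: smoothing.} For every $j$, a parametrix for a power of $\Delta$ gives $v=k_1*\Delta^{j'}v+k_2*v$, with radial kernels of compact support and class $C^j$. The estimates below involve only a $C^j$-norm of the kernels. So we may replace $v,v'$ by $k*v,k'*v'$ with $k,k'$ smooth.

Let $G=\langle\Phi,\Theta(v')\rangle$ or $G=\langle\Theta(v),\Theta(v')\rangle$. This is a rapidly decreasing function on $\SL_2(F)\backslash\SL_2(\A)/\SL_2(\hat\OO)$. Let $G_N$ be its constant term. As $\Theta(v')$ has no constant term, we may replace $\Phi$ by $\Phi^\flat$ in computing $G_N$. Proposition \ref{growth} and Lemma \ref{cusp} give, for $\nu\ge A$,
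\begin{equation}\label{Gbound}
\int_{\mathfrak{S}}|G|\ll M^A,\qquad\int_{\mathfrak{S}}|G_N|\,\Ht^\nu\ll M^{\nu+1/2+\eps}.
\end{equation}
Here the measure in the height is $d\Ht/\Ht^2$. The same bounds hold for right derivatives of $G$.

\emph{Step 2: Poisson summation.} Let $b$ be an idele with $|b|\le1$. Let $f=1_{\hat\OO^2}\otimes f_\infty$, with $f_\infty$ smooth and supported near $(0,1)$. Then
\[
E(g):=|b|^2\sum_{w\in F^2}f(bwg)=\int f+\sum_{w\ne0}\hat f(b^{-1}wg),
\]
where $\hat f$ is the symplectic Fourier transform. On $\mathfrak{S}$, the terms $w=(0,*)$ are left $N(\A)$-invariant and sum to $O(|b|^{2\nu}\Ht^\nu)$. The other terms sum to $O(|b|^{2\nu})$. Above a fixed height, the integral of $G$ against an $N(\A)$-invariant function involves only $G_N$. So \eqref{Gbound} gives
\[
\int GE=\int f\cdot\int G+O\bigl(|b|^{2\nu}M^{\nu+1/2+\eps}\|f_\infty\|_{C^j}\bigr)
\]
for some $j=j(\nu)$.

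On the other hand, unfolding shows that $\int GE$ is a constant multiple of $\int f_\infty\,I_b$, where
\[
I_b((0,1)g_\infty)=\sum_{\fc}\Nm\fc^{-2}\,G_N(\mathbf{m}(ba_\fc)g_\infty)
\]
and $a_\fc$ is a finite idele generating $\fc^{-1}$. Apply this also to the right derivatives of $G$, whose integrals vanish. We find that $I_b-c_1\int G$ and its derivatives are $O(|b|^{2\nu}M^{\nu+1/2+\eps})$ as distributions of order $j$ near $(0,1)$, for a constant $c_1>0$. By the Sobolev inequality,
\begin{equation}\label{point}
\sum_{\fc}\Nm\fc^{-2}G_N(\mathbf{m}(ba_\fc))=c_1\int G+O(|b|^{2\nu}M^{\nu+1/2+\eps}).
\end{equation}

\emph{Step 3: the coefficients.} By \eqref{coef},
\[
G_N(\mathbf{m}(a))=|a|^3\sum_n(h\bar h')(a_\infty^2n)\,\langle c_{a_f}(n),c'_{a_f}(n)\rangle .
\]
Average \eqref{point} over the idele classes $b$ with $|b|=Y^{-1/2}$. By \S\ref{s41}, the left side becomes a fixed multiple of $Y^{-3/2}S(Y)$, where $\kappa$ is the integral of $h\bar h'$ along the fibers of $\Nm$. Every $\kappa$ arises in this way. This proves \eqref{asymp} with some constant $O(M^A)$ in the main term. By \eqref{mellin} that constant is $\tilde\kappa(3/2)\beta$, where
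\[
\beta=\operatorname{Res}_{s=3/2}\zeta_F(2s-1)R(s).
\]

\emph{Step 4: properties of $\beta$.} It is Hermitian and semidefinite by the definition of $S(Y)$. The estimates above involve only finitely many derivatives of $v,v'$, so it is continuous. For fixed $h,h'$, the value $\beta(k*v,k'*v')$ is a fixed multiple of $\int G$. Since $\Omega_\tau$ is symmetric, \eqref{casimir} gives the last identity for smoothed functions, and hence in general. Finally, $\Theta(v')$ is a sum of functions in the images of the $\Omega_\tau$, again by \eqref{casimir}. So it is orthogonal to $\Phi$, and $\beta(\lambda,c')=0$.
\end{proof}

Put $\varrho(s)=(s-1)(s-\frac32)\zeta_F(2s-1)$, an entire function.

\begin{corollary}\label{cont}
The function $\varrho(s)R(s)$ is entire, with value $\beta/2$ at $s=3/2$. For each $A_1$ there is $A_2$ such that, locally uniformly in $\Rea s<A_1$,
\[
\varrho(s)R(s)\ll M^{A_2}+M^{2-\Rea s+\eps}.
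\]
\end{corollary}

\begin{proof}
Use \eqref{mellin}, with $\tilde\kappa$ nonzero near the given point. For $Y\le1$ we have $S(Y)\ll M^A$, and $S(Y)=0$ unless $Y\gg1/M$. For $Y\ge1$ use \eqref{asymp} with $\nu=\max(A,\frac32-\Rea s+\eps)$.
\end{proof}

\section{The double Dirichlet series}\label{s5}

We now prove Theorem \ref{period}. Fix $\tau$ and put
\[
P(\fa,\Lambda)=c[p^\tau](\Lambda),\qquad\beta_j(\fa)=\beta(\Delta^jp^\tau,p^\tau)\quad(j\ge-1).
\]
By Proposition \ref{rs}, distinct eigenspaces of $\Delta$ over $\tau$ are orthogonal for $\beta$. Writing $p^\tau=\sum_\theta p_\theta$ with $\Delta p_\theta=\theta p_\theta$, we get
\begin{equation}\label{spectral}
\beta_j(\fa)=\sum_{\theta>0}\theta^j\beta(p_\theta,p_\theta)\ge0,\qquad\beta_j(\fa)\ll_jM^A.
\end{equation}
Likewise, functions over different places are orthogonal for $\beta$. So \eqref{decomp} gives
\begin{equation}\label{residue}
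\beta(\ell,c[p^\tau])=\beta(u^\tau,p^\tau)=-2\pi\beta_{-1}(\fa).
\end{equation}

\subsection{The curves through a point}

Let $z$ be a special point over $\tau$. Take disc coordinates centered at $z$, and identify the positive plane $z^\perp$ with $\C$. For $x\in z^\perp$ nonzero, the disc $\D_x$ is $z_1=(x/\bar x)z_2$. Since $\omega$ is mixed, the value of $p$ at $z$ along $\D_x$ is
\begin{equation}\label{direction}
a\,x/\bar x+b\,\bar x/x,
\end{equation}
where $a$ and $b$ are fixed multiples of the two coefficients of $\omega$ at $z$. Hence there is a \emph{harmonic} quadratic form $P_\Lambda$ on $\Lambda\otimes_\tau\R$ such that $P(\fa,\Lambda)=P_\Lambda(x)/\tau(q(x))$ for $0\ne x\in\fa$.

Put $\gamma(w)=\pi^{-dw}\Gamma(w+1)\Gamma(w)^{d-1}\zeta_F(2w)$ and
\[
\xi_\Lambda(w)=(D^2\|\Lambda\|)^{w/2}\gamma(w)\sum_{\fa\subset\Lambda}\overline{P(\fa,\Lambda)}\,\|\fa\|^{-w}.
\]

\begin{lemma}\label{epstein}
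The function $\xi_\Lambda$ is entire, and $\xi_\Lambda(1-w)=\xi_\Lambda(w)$. Locally uniformly in $w$, it is $O(\|\Lambda\|^{A+|\Rea w|/2})$.
\end{lemma}

\begin{proof}
Let $f=1_{\hat\Lambda}\otimes\overline{P_\Lambda}\,e^{-\pi\Tr q}$. Up to a constant and the first factor, $\xi_\Lambda(w)$ is
\[
\int_{\A^\times/F^\times}\sum_{x\ne0}f(ax)|a|^{2w}d^\times a.
\]
As $P_\Lambda$ is harmonic of degree two, the Fourier transform multiplies the archimedean factor by $-1$, and $f(0)=\hat f(0)=0$. So the integral is entire and bounded in vertical strips.

Poisson summation replaces $\Lambda$, of covolume $D\|\Lambda\|^{1/2}$, by its dual for the trace form. A line $\fa$ corresponds to the perpendicular line in the dual, which has norm $D^{-2}\|\fa\|/\|\Lambda\|$. Passing to the perpendicular changes the sign of $P$. This gives the functional equation. The bound is clear for $\Rea w\ge2$. It follows elsewhere from the functional equation and the Phragm\'en--Lindel\"of principle.
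\end{proof}

\subsection{The upper bound}

\begin{proposition}\label{upper}
We have $\sum'_{\|\fa\|\le Y}\beta_0(\fa)\ll Y^{2+\eps}$.
\end{proposition}

\begin{proof}
Let $R_\fa(s)$ be the series $R(s)$ for $c=\ell$ and $c'=c[p^\tau]$. Write $w=s_1-s_2$ and $\sigma_j=\Rea s_j$. We sum
\[
\ell(\Lambda)\overline{P(\fa,\Lambda)}\,\|\fa\|^{-s_1}\|\Lambda/\fa\|^{-s_2}
\]
over all pairs $\fa\subset\Lambda$, in two orders. Since $\ell(\Lambda)$ does not depend on $\fa$, we obtain two expressions for one function:
\begin{align}
\mathcal{Z}(s_1,s_2)&=\varrho(s_1-\tfrac12)\,\varrho(s_2)\sump_\Lambda\ell(\Lambda)\|\Lambda\|^{-(s_1+s_2)/2}\,\xi_\Lambda(w)\label{first}\\
&=\varrho(s_1-\tfrac12)\,D^w\gamma(w)\sump_\fa\|\fa\|^{-s_1}\,\varrho(s_2)R_\fa(s_2).\label{second}
\end{align}

By Proposition \ref{growth} and Lemma \ref{epstein}, the series \eqref{first} is holomorphic on a tube
\[
\mathcal{T}_0=\{\sigma_1>A_0+\tfrac12,\ \sigma_2>A_0\}
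\]
with $A_0>2$. There it is invariant under $\iota(s_1,s_2)=(s_2+\frac12,s_1-\frac12)$. By Corollary \ref{cont}, the series \eqref{second} is holomorphic on
\[
\mathcal{T}_1=\{\sigma_1>A_3,\ \sigma_2<A_0+1,\ \sigma_1+\sigma_2>3\}
\]
for some $A_3>A_0+3$. The two series agree on $\mathcal{T}_0\cap\mathcal{T}_1$, and $\mathcal{T}_1$ is disjoint from $\iota\mathcal{T}_1$. So $\mathcal{Z}$ extends to the connected tube $\mathcal{T}_0\cup\mathcal{T}_1\cup\iota\mathcal{T}_1$.

Bochner's theorem \cite[Theorem 2.5.10]{Ho} says that a holomorphic function on a connected tube extends to its convex hull. Here the convex hull is $\{\sigma_1+\sigma_2>3\}$.

Now set $s_2=3/2$. By \eqref{residue}, for $\sigma_1$ large,
\[
\mathcal{Z}(s_1,\tfrac32)=-\pi\,\varrho(s_1-\tfrac12)\,D^{s_1-3/2}\gamma(s_1-\tfrac32)\sump_\fa\beta_{-1}(\fa)\|\fa\|^{-s_1}.
\]
The left side is holomorphic for $\sigma_1>3/2$. The factor before the sum is holomorphic and nonzero at each real $s_1>2$. The coefficients are nonnegative, so by Landau's theorem the series converges for $s_1>2$. Hence $\sum'_{\|\fa\|\le Y}\beta_{-1}(\fa)\ll Y^{2+\eps}$.

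By \eqref{spectral} and H\"older's inequality,
\[
\sump\beta_0\le\Bigl(\sump\beta_{-1}\Bigr)^{j/(j+1)}\Bigl(\sump\beta_j\Bigr)^{1/(j+1)}.
\]
The last sum is $O_j(Y^A)$ with $A$ independent of $j$. Taking $j$ large finishes the proof.
\end{proof}

Apply \eqref{asymp} with $c=c'=c[p^\tau]$, $\kappa\ge0$ and $M\asymp Y$, and sum over $\fa$. Proposition \ref{upper} gives
\begin{equation}\label{small}
\sump_{\|\fa\|\asymp Y}\ \sump_{\Lambda\supset\fa,\ \|\Lambda/\fa\|\asymp Y}|P(\fa,\Lambda)|^2\ll Y^{7/2+\eps}.
\end{equation}

\subsection{The lower bound}

Fix $\mu\in(L^\vee/L)^2$. For a totally positive Gram matrix $T$, let $P_T$ be the period for $\Lambda=\OO^2$ with form $T$ and marking $\mu$, and $\fa=\OO\oplus0$. Suppose that $P_{T_0}\ne0$ for some $T_0$.

Let $X_i$ lie over $\tau$, and fix a pair $x^0=(x^0_1,x^0_2)$ in $V_i\otimes_\Q\R$ which is orthonormal at every place. For $\gamma\in H_\infty$, let $f_i(\gamma)$ be the value of $p$ at $z(\gamma x^0)$ along $\D_{\gamma x_1^0}$. Since $\omega$ is harmonic, $f_i$ is an automorphic form on $\Gamma_i\backslash H_\infty$. By \cite[Theorem 1]{HC} there is $k_i\in C_c^\infty(H_\infty)$ with $f_i*k_i=f_i$.

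By the Gram--Schmidt process, a totally positive pair $x$ determines its Gram matrix $T(x)$ and an orthonormal pair $\gamma_x(x_1^0,\pm x_2^0)$. The element $\gamma_x$ is defined modulo the compact stabilizer $K_0$ of $x^0$, under which $f_i$ is invariant. Choose a smooth function $h$ of compact support on the totally positive matrices with $h(T_0)\neq0$, and put
\[
\phi_i(x)=h(T(x))\int_{K_0}k_i(\gamma_x\gamma_0)\,d\gamma_0 .
\]
This is smooth with compact support, and
\[
\int_{H_\infty}f_i(\gamma)\phi_i(\gamma^{-1}x)\,d\gamma=h(T(x))f_i(\gamma_x).
\]

Consider the theta lift to $\mathrm{Sp}_4(F\otimes\R)$ given by
\[
\vartheta(g)=\sum_{\sigma_i=\tau}\int_{\Gamma_i\backslash H_\infty}f_i(\gamma)\sum_{x\in\mu+L_i^2}(r(g)\phi_i)(\gamma^{-1}x)\,d\gamma .
\]
It is continuous and left invariant under a congruence subgroup. Its $T$-th Fourier coefficient at $g_t=\mathrm{diag}(t,t,t^{-1},t^{-1})$, for $t>0$ real, is $t^{4d}h(t^2T)P_T$. In particular $\vartheta\neq0$.

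As $t\to0$, the translates by $g_t$ of the compact orbit of the Siegel unipotent radical become equidistributed. This is the standard consequence of mixing for expanding horospheres \cite{KM}. Apply it to $|\vartheta|^2$ times a cutoff function, and use Parseval's identity. We get
\[
\liminf_{t\to0}\ t^{8d}\sum_T|h(t^2T)P_T|^2>0.
\]
Put $Y=t^{-2d}$. The pairs $\fa\subset\Lambda$ occurring here have $\|\fa\|\asymp\|\Lambda/\fa\|\asymp Y$, and each class occurs for $O(1)$ matrices $T$. So the left side of \eqref{small} is $\gg Y^4$. This contradiction proves Theorem \ref{period}. \qed

\section{Products of Shimura curves}\label{s6}

\subsection{Reduction to toric periods}

For each real place $\sigma$, let $B^\sigma$ be the quaternion algebra with the same finite ramification as $B$ which is split at $\sigma$ and at no other real place. Let $G^\sigma=(B^\sigma)^\times/F^\times$, and write $G(\A_f)$ for the common group of finite adelic points. The curve $C$ is uniformized at $\sigma$ by $G^\sigma$ \cite[\S3.1]{YZZ2}. A \emph{Hecke curve} in $C\times C$ is a component of the image of a curve of higher level under two Hecke translations.

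Take $V^\sigma=(B^\sigma,\Nrd)$. Then
\[
H^\sigma=\{(g_1,g_2)\mid\Nrd g_1=\Nrd g_2\}/F^\times,
\]
acting by $x\mapsto g_1xg_2^{-1}$. For $K$ small we obtain a finite $F$-morphism $X\to C\times C$, which sends special curves to Hecke curves.

Let $\mathcal{N}$ be the space of $(1,1)$-classes in $H^1\otimes H^1$, with $F_\infty^*\omega=-\omega$, which are orthogonal to all higher Chow cycles supported on Hecke curves. Cycles can be pushed forward, so this condition is stable under raising the level. We take the union over all levels, which is a $G(\A_f)^2$-module. We will show that $\mathcal{N}=0$.

Suppose not. Conjugation exchanges $H^{1,0}\otimes H^{0,1}$ and $H^{0,1}\otimes H^{1,0}$. So for some $\tau$ the projection of $\mathcal{N}$ to $H^{1,0}\otimes H^{0,1}$ at $\tau$ is nonzero. From now on $B=B^\tau$, $G=G^\tau$, and $[G]=G(F)\backslash G(\A)$.

Say that an automorphic representation $\pi$ of $G(\A)$ has \emph{weight two} if it is the weight two discrete series at $\tau$ and trivial at the other real places. Let $\pi^+$ be its space of lowest weight vectors. Then $H^{1,0}=\bigoplus\pi^+$, a sum of pairwise nonisomorphic irreducible $G(\A_f)$-modules. So the projection of $\mathcal{N}$ contains $\pi_1^+\otimes\overline{\pi_2^+}$ for some $\pi_1,\pi_2$.

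\begin{lemma}\label{vanish}
Let $f_j\in\pi_j^+$.
\begin{enumerate}
\item $\int_{[G]}f_1\bar f_2\cdot\chi\circ\Nrd=0$ for every quadratic or trivial character $\chi$ with $\chi_\tau=1$.
\item Let $E\subset B$ be a CM extension of $F$, and $\T=E^\times/F^\times$. Let $g\in G(F_\tau)^+$ conjugate $\SO(2)$ to $\T(F_\tau)$. Then $\int_{[\T]}(f_1\bar f_2)(tg)\,dt=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $\omega\in\mathcal{N}$ with projection $f_1\otimes\bar f_2$.

(1) As in Lemma \ref{ell}, $\omega$ has integral zero on each complex component of the diagonal, at any level. The function $\chi\circ\Nrd$ is locally constant on the diagonal, and it is $F_\infty$-invariant because $\chi_\tau=1$. So the two types in $\omega$ contribute equally to the integral of $(\chi\circ\Nrd)\,\omega$, and each contribution is zero.

(2) Let $x$ be an $F$-basis of $E$. Its stabilizer in $H^\tau$ is the diagonal copy of $\T$. By Witt's theorem, $Kx$ is compact and open in the set of finite adelic pairs with Gram matrix $T(x)$. So it is the intersection of that set with finitely many cosets of $L'^2$, for a small lattice $L'$.

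Apply Theorem \ref{period} to the pullback of $\omega$, with the lattice $L'$ and a correspondingly smaller level. It shows that $p$, taken along the curves defined by $x_1$, has sum zero over the points
\[
[z,t],\quad[\bar z,t],\qquad t\in\T(F)\backslash\T(\A_f)/(K\cap\T(\A_f)).
\]
Here $z,\bar z$ are the two orientations of $E^\perp$. Since $p$ is $F_\infty$-invariant, the sum over the points $[z,t]$ is zero. This holds for every $x_1\in E^\times$. By \eqref{direction}, the two types in $\omega$ therefore have sum zero separately. For the type $H^{1,0}\otimes H^{0,1}$ this is the assertion.
\end{proof}

\subsection{A nonzero period}

We use the following results. Let $\Pi$ be an infinite-dimensional automorphic representation of $G(\A)$, and let $E\subset B$ be a quadratic extension with character $\eta$.

\begin{itemize}
\item[(W)] The period along $[\T]$ is nonzero on $\Pi$ if and only if every $\Pi_v$ has a nonzero $\T(F_v)$-invariant functional and $L(\frac12,\Pi)L(\frac12,\Pi\otimes\eta)\ne0$. The local condition depends only on $E_v$, and is automatic for principal series. The local conditions together imply that the two root numbers have product $1$. This is due to Waldspurger, Tunnell and Saito; see \cite[Theorems 1.3, 1.4]{YZZ2}.
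\item[(FH)] If $\Pi\otimes\eta$ has root number $1$, there is a quadratic character $\eta'$, equal to $\eta$ at any given finite set of places, with $L(\frac12,\Pi\otimes\eta')\ne0$ \cite[Theorem B]{FH}.
\item[(R)] A tempered cuspidal representation of $\mathrm{GO}(V^\tau)(\A)$ has a nonzero theta lift to $\mathrm{GSp}_4$ if all its local components do \cite[Theorem 8.3]{Ro}.
\end{itemize}

If $\pi_1\ne\pi_2$, then (R) applies to some representation lying over $\pi_1\boxtimes\pi_2$. Indeed, each local component has a constituent of its induction to $\mathrm{GO}$ which occurs in the correspondence, and every choice of local constituents is automorphic \cite[\S\S3, 7]{Ro}. Temperedness holds by \cite{Bla}.

\begin{proposition}\label{nonzero}
Assertions (1) and (2) of Lemma \ref{vanish} cannot both hold for all $f_j\in\pi_j^+$.
\end{proposition}

\begin{proof}
Assume (1). Taking $\chi=1$, we see that $\pi_1\ne\pi_2$. Note that $\bar\pi_j=\pi_j$.

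\emph{Step 1: some torus.} By (R), some vector in $\pi_1\boxtimes\pi_2$ has a nonzero theta lift from $H^\tau$ to $\mathrm{Sp}_4$. Its Fourier coefficients are integrals of periods along stabilizers of pairs in $V^\tau$. For a dependent pair the stabilizer is $H^\tau$ or a conjugate of the diagonal $G$, and the period vanishes because $\pi_1\neq\pi_2$. So an independent pair contributes. Hence there are a quadratic subfield $E_0\subset B$, with torus $\T_0$, and vectors $\varphi_j\in\pi_j$ with
\[
\int_{[\T_0]}\varphi_1\bar\varphi_2\ne0.
\]

We may assume that each $\varphi_j$ lies in the holomorphic or the antiholomorphic half of $\pi_j$ at $\tau$. Suppose that the halves differ. Then $E_0$ is split at $\tau$, since otherwise the weights of $\T_0(F_\tau)$ cannot cancel. Translate $\varphi_2$ on the right by an element of $E_0^\times$ of negative norm at $\tau$. This changes its half and does not change its restriction to $\T_0(\A)$. So the halves may be taken equal. After conjugating and approximating, both $\varphi_j$ are holomorphic and $\SO(2)$-finite.

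\emph{Step 2: an irreducible component.} Expand $\varphi_1\bar\varphi_2$ spectrally on the compact space $[G]$. Some component $\Pi$ has a nonzero period along $[\T_0]$. The tensor product of a lowest and a highest weight module of $\mathfrak{sl}_2$ is generated by the product of the extreme vectors. So $\Pi$ is not orthogonal to the space $W$ spanned by the products $f_1\bar f_2$ with $f_j\in\pi_j^+$. In particular $\Pi_\tau$ has an $\SO(2)$-fixed vector, and $\Pi$ is trivial at the other real places.

The uniform closure $\overline{W}$ contains all $\SO(2)$-fixed vectors of $\Pi$. To see this, take $f\in W$ with nonzero component $f_\Pi$. Let $T_1,T_2,\dots$ be the Hecke operators at the primes outside its level, with eigenvalues $a_j$ on $\Pi$. Put $\mathcal{P}=\sum_j\delta_j(T_j-a_j)^2$, with $\delta_j>0$ so small that the sum converges in operator norm on continuous functions and $0\le\mathcal{P}\le1$ on $L^2$. The spectral expansion of $f$ converges absolutely and uniformly. By strong multiplicity one, $(1-\mathcal{P})^nf\to f_\Pi$ uniformly. Thus $f_\Pi\in\overline{W}$, and we conclude by the irreducibility of the finite part of $\Pi$.

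To contradict (2), it now suffices to find a CM torus along which $\Pi$ has a nonzero period.

\emph{Step 3: a CM torus.} Suppose first that $\Pi=\chi\circ\Nrd$. By (1) we have $\chi_\tau\ne1$. As the period along $[\T_0]$ is nonzero, $\chi$ is the character of $E_0$. So $E_0$ is complex at $\tau$. It is complex at the other real places because $B$ is ramified there. Thus $\T_0$ is itself a CM torus.

Otherwise $\Pi_\tau$ is an irreducible principal series. By (W), $L(\frac12,\Pi)\ne0$ and the local conditions hold for $E_0$. Consider the CM extensions $E$ which agree with $E_0$ at the finite places where $B$ or $\Pi$ ramifies. They embed in $B$ and satisfy all the local conditions, so $\Pi\otimes\eta$ has root number $1$. By (FH) one of them has $L(\frac12,\Pi\otimes\eta)\ne0$. By (W) its period is nonzero.
\end{proof}

\subsection{Proof of the main results}

\begin{proof}[Proof of Theorem \ref{main}]
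Lemma \ref{vanish} and Proposition \ref{nonzero} show that $\mathcal{N}=0$. Let $\omega$ be any $(1,1)$-class with $F_\infty^*\omega=-\omega$ which is orthogonal to the cycles in the theorem. Using constant functions as in Lemma \ref{ell}, it has integral zero on every complex component of a fiber. So it lies in $H^1\otimes H^1$, hence in $\mathcal{N}$, and is zero. This proves surjectivity over $F$.

Now let $\omega$ be a $(1,1)$-class over a single place $\tau$ which is orthogonal to all complex cycles. Its two $F_\infty$-eigencomponents have the same property. The anti-invariant one, extended by zero to the other places, vanishes by the first part. Choose a quadratic character $\chi$ with $\chi_\tau\ne1$. At a higher level it defines a locally constant function on the first factor, on which $F_\infty$ acts by $-1$. Multiplying the invariant component by this function makes it anti-invariant and keeps it orthogonal to complex cycles. So it vanishes too.
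\end{proof}

\begin{proof}[Proof of Theorem \ref{integral}]
The motive $h^1(A_j)$ is a direct summand of $h^1(C)$, cut out by a correspondence $e_j$ over $F$. Since $\mathcal{N}=0$, it suffices to show that $(e_1\times e_2)\zeta$ is integral at $\fp\notin\Sigma$ for every cycle $\zeta$ supported on Hecke curves.

The curve $C$ has good reduction at $\fp$. The Hecke correspondences prime to $\fp$ extend to the smooth model, and $T_\fp$ reduces to the sum of the Frobenius correspondence and its transpose \cite{Ca}. The boundary of $\zeta$ at $\fp$ is a combination of components of reductions of Hecke curves. By the congruence relation, each geometric component is the composite of a power of Frobenius, or of its transpose, with the reduction of a curve $Y\subset(C\times C)_{\bar F}$.

The projectors commute with Frobenius and its transpose. The curve $Y$ induces the zero map between $A_1$ and $A_2$, because $\mathrm{Hom}_{\bar F}(A_1,A_2)=0$. So the boundary of $(e_1\times e_2)\zeta$ vanishes. By the localization sequence the class is integral at $\fp$.
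\end{proof}

\begin{proof}[Proof of Corollary \ref{rank}]
If $d$ is odd, take $B$ split at all finite places. If $d$ is even, let it ramify at one common multiplicative prime and at no other finite place. By the Jacquet--Langlands correspondence, the Eichler--Shimura relation and Faltings' theorem, both curves are quotients of the Jacobian of some $C$ whose level is maximal at the primes of good reduction. Each real place contributes one dimension to the Deligne cohomology, so Theorem \ref{integral} gives $d$ classes.

The Rankin--Selberg $L$-function has gamma factor $\Gamma_\C(s)^d\Gamma_\C(s-1)^d$ and a functional equation under $s\mapsto3-s$. It is finite and nonzero at $s=2$, as the two newforms are distinct. Hence it vanishes to order $d$ at $s=1$.
\end{proof}

\end{document}
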